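\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\title[Finiteness of chain recurrence classes]{Finiteness of chain recurrence classes for star flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{lemma}{Lemma}
\newtheorem*{thA}{Theorem A}
\newtheorem*{thB}{Theorem B}
\newtheorem*{cor}{Corollary}

\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{abstract}
We prove that, for every $1\le r\le\infty$, a $C^r$ open and dense set of multi-singular hyperbolic vector fields has finitely many chain recurrence classes, the nontrivial ones having positive entropy. In particular, this holds for a $C^1$ open and dense set of star flows, and $C^1$-generic vector fields without points accumulated by periodic orbits of different indices have a spectral decomposition. We also construct, in every dimension $n\ge3$, a smooth star flow with infinitely many classes. So the finiteness conjecture of Zhu, Gan and Wen holds on an open and dense set but fails in general.
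\end{abstract}

\maketitle

\section{Introduction}

\noindent
A basic problem in differentiable dynamics is to decide when the recurrent behavior of a system splits into finitely many pieces. Axiom A systems without cycles have this property. The work of Liao and Ma\~n\'e on the stability conjecture singled out a natural weaker hypothesis, the {\em star condition}: no $C^1$ small perturbation has a nonhyperbolic closed orbit. For diffeomorphisms \cite{ao}, \cite{h} and for flows without singularities \cite{gw} it turned out to be equivalent to Axiom A without cycles. The geometric Lorenz attractor \cite{GW} shows that this equivalence fails in the presence of singularities. Still, Morales and Pacifico \cite{mp} obtained a finite decomposition for $C^1$-generic star flows in dimension three. Zhu, Gan and Wen \cite{zgw} (see also \cite{sgw}) conjectured that the chain recurrent set of every star flow is singular-hyperbolic and consists of finitely many classes, and Arbieto and Morales \cite{am} conjectured that $C^1$-generic star flows are sectional-Axiom A. In this direction, Arbieto, Morales and Santiago \cite{ams} proved that a $C^1$-generic vector field without points accumulated by periodic orbits of different indices has finitely many sinks and sectional-hyperbolic transitive Lyapunov stable sets with residual basin of attraction.

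The hyperbolicity part of these conjectures is now well understood. Shi, Gan and Wen \cite{sgw} proved it generically for Lyapunov stable classes and in dimension four. It fails for some nongeneric flows in dimension three \cite{bm}, and robustly in dimension five \cite{dl}. The right notion is the {\em multi-singular hyperbolicity} of Bonatti and da Luz \cite{bdl}, which holds on a $C^1$ open and dense set of star flows. As for the finiteness part, Pacifico, Yang and Yang \cite{pyy} proved that a nontrivial class of a $C^1$-generic star flow is either isolated with positive entropy, or sectional-hyperbolic (up to reversing time) without periodic orbits, and they conjectured that the latter classes do not exist. The Lyapunov stable classes are then finitely many attractors \cite{pyy0}, \cite{pyy}, \cite{cy}. A recent preprint of Rego and Vivas \cite{rv} states that, $C^1$-generically, a nontrivial sectional-hyperbolic class either consists of connections between singularities or is robustly a homoclinic class. Together with \cite{pyy} and the Kupka--Smale theorem, that statement would give finiteness for $C^1$-generic star flows. These results concern the $C^1$ topology only, as they depend on the connecting lemmas.

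In this paper we prove finiteness on an open and dense set of multi-singular hyperbolic flows in {\em every} $C^r$ topology. The proof uses neither a connecting lemma nor \cite{rv}. We also show that finiteness does not hold for all star flows, even in dimension three. We now give the precise statements.

Throughout, $M$ is a closed Riemannian manifold of dimension $n\ge3$, and $\cX^r$ is the space of $C^r$ vector fields on $M$ with the $C^r$ topology. The flow of $X$ is $X_t$, and $\Sing(X)$ is its set of singularities. A {\em closed orbit} is a singularity or a periodic orbit. We call $X$ a {\em star flow} if all closed orbits of all vector fields $C^1$ close to $X$ are hyperbolic.

An {\em $\eps$-chain} is a sequence $x_0,\dots,x_k$, $k\ge1$, with $d(X_{t_i}(x_i),x_{i+1})<\eps$ for some $t_i\ge1$. Two points are in the same {\em chain recurrence class} (briefly, {\em class}) if for every $\eps>0$ there are $\eps$-chains from each to the other. The union of the classes is the {\em chain recurrent set}. A class is {\em singular} if it contains a singularity, and {\em nontrivial} if it is not a single closed orbit. The class of a singularity $\sigma$ is denoted by $C(\sigma)$.

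A compact invariant set with hyperbolic singularities is {\em sectional-hyperbolic} if it has a dominated splitting $E^s\oplus E^c$, $\dim E^c\ge2$, such that $DX_t$ contracts $E^s$ and expands the area of every plane in $E^c$ at a uniform exponential rate. We say that $X$ has a {\em spectral decomposition} if its nonwandering set is a finite disjoint union of transitive sets. It is {\em sectional-Axiom A} if, moreover, these sets have dense closed orbits and each is hyperbolic, or sectional-hyperbolic for $X$ or $-X$.

At a regular point $x$ let $N_x=X(x)^\perp$. The {\em linear Poincar\'e flow} $\psi_t:N_x\to N_{X_t(x)}$ is $DX_t$ followed by the orthogonal projection. We write $m(\cdot)$ for the minimal norm. Following \cite{clyz}, a compact invariant set $\Lambda$ is {\em multi-singular hyperbolic} if there are $K,\eta>0$ and a $\psi_t$-invariant splitting $N^s\oplus N^u$ over $\Lambda\setminus\Sing(X)$, of constant dimensions, such that:
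\begin{enumerate}
\item[(M1)] $\|\psi_t|N^s_x\|\le Ke^{-\eta t}\,m(\psi_t|N^u_x)$ for all $x$ and all $t\ge0$.
\item[(M2)] For each neighborhood $V$ of $\Lambda\cap\Sing(X)$ there is $K_V$ such that $\|\psi_t|N^s_x\|\le K_Ve^{-\eta t}$ and $m(\psi_t|N^u_x)\ge K_V^{-1}e^{\eta t}$ whenever $t\ge0$ and $x,X_t(x)\in\Lambda\setminus V$.
\item[(M3)] Each singularity $\sigma\in\Lambda$ has an invariant splitting $E^{ss}\oplus E^c\oplus E^{uu}$ of dimensions $\dim N^s$, $1$, $\dim N^u$. The eigenvalue $\lambda$ of $DX(\sigma)$ on $E^c$ is nonzero and, for some $\mu>|\lambda|$, the eigenvalues on $E^{ss}$ and $E^{uu}$ have real parts $<-\mu$ and $>\mu$ respectively. One of the strong manifolds $W^{ss}(\sigma)$, $W^{uu}(\sigma)$ meets $\Lambda$ only at $\sigma$.
\end{enumerate}
In \cite{clyz}, (M2) is required for one isolating neighborhood. This is equivalent, since points of that neighborhood which are away from the singularities leave it in bounded positive or negative time. One of the bundles may be zero, and the assertions about it are then void. We denote by $\cM^r$ the set of {\em multi-singular hyperbolic vector fields} in $\cX^r$, that is, those for which every class is a hyperbolic singularity or a multi-singular hyperbolic set. It is an open set of star flows.

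Our main result is the following.

\begin{thA}
For every $1\le r\le\infty$ there is a $C^r$ open and dense subset $\mathcal O^r$ of $\cM^r$ such that every $X\in\mathcal O^r$ has finitely many chain recurrence classes. Their number is locally constant on $\mathcal O^r$, and each nontrivial class has positive topological entropy and contains periodic orbits. The set $\mathcal O^1$ is open and dense in the set of all star flows.
\end{thA}

The proof has two parts. First we show that the set where infinitely many classes accumulate has zero entropy. As in \cite{pyy}, the point is to make unstable manifolds of periodic orbits cross stable manifolds of singularities, but we need no genericity. Then we translate the unstable manifold of a singularity along $E^c$ and show that, for almost every translation, it escapes entirely from a neighborhood of a given set of zero entropy. This is in the spirit of the parameter exclusion of Palis and Takens \cite{pt} for thin horseshoes.

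For $r=1$ we obtain the following strengthening of the theorem of \cite{ams}. It also shows that the spectral decomposition assumed in the corollary of that paper always exists.

\begin{cor}
Let $X\in\cX^1$ be a $C^1$-generic vector field which is a star flow, or has no points accumulated by hyperbolic periodic orbits of different Morse indices. Then $X$ has a spectral decomposition: its nonwandering set equals its chain recurrent set and is a finite disjoint union of hyperbolic singularities and isolated multi-singular hyperbolic homoclinic classes. The Lyapunov stable pieces are sinks or sectional-hyperbolic attractors, and the union of their basins is open and dense. If $n\le4$, then $X$ is sectional-Axiom A.
\end{cor}

By \cite{dl} the last assertion does not extend to $n=5$. Our second theorem shows that Theorem A does not extend to all of $\cM^r$, and it disproves the finiteness conjecture of \cite{zgw} in its original form.

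\begin{thB}
For every $n\ge3$ there is a $C^\infty$ multi-singular hyperbolic star flow on a closed $n$-manifold with infinitely many chain recurrence classes. Apart from finitely many hyperbolic singularities, its chain recurrent set lies in a sectional-hyperbolic set.
\end{thB}

Two points remain open for $r\ge2$. We do not prove that the classes are transitive or that the basins of the attractors are dense. Nor do we prove that $\cM^r$ is $C^r$ dense among the star flows; Bonatti and da Luz \cite{bdl} ask whether it contains them all.

\section{Proof}

\noindent
We begin with the known results that we need. A hyperbolic singularity $\sigma$ of a compact invariant set $\Lambda$ is {\em active} if both $W^s(\sigma)$ and $W^u(\sigma)$ meet $\Lambda\setminus\{\sigma\}$.

\begin{lemma}\label{known}
\begin{enumerate}
\item If $\Lambda$ is multi-singular hyperbolic for $X$, then so is the maximal invariant set in a small neighborhood of $\Lambda$, for every vector field $C^1$ close to $X$ \cite[Theorem B]{clyz}.
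\item $\cM^1$ is open and dense in the set of star flows \cite{bdl}, \cite{clyz}.
\item A multi-singular hyperbolic set without singularities is hyperbolic. A sectional-hyperbolic set whose singularities are active is multi-singular hyperbolic \cite[Theorem C]{clyz}.
\item For a star flow, the support of an ergodic measure of positive entropy is accumulated by periodic orbits. This follows from Liao's shadowing lemma; see \cite[Section 2.2]{lsww} and \cite[Section 2.2]{pyy}.
\end{enumerate}
\end{lemma}

We also use the following standard facts (c.f. \cite{co}). A class is connected, and its points are joined by chains inside it. A Hausdorff limit of classes of vector fields converging to $X$ lies in a class of $X$. The hyperbolic singularities of a nontrivial class are active. A hyperbolic nonsingular class is a basic set, so it has dense periodic orbits and is isolated in the chain recurrent set, and its continuation is a class of each nearby vector field.

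Until Lemma \ref{typical} we fix $X\in\cX^1$ and a multi-singular hyperbolic set $\Lambda$ whose singularities are active. A singularity of $\Lambda$ is {\em Lorenz-like} if $\lambda<0$. Then $W^{uu}(\sigma)=W^u(\sigma)$, so $W^{ss}(\sigma)\cap\Lambda=\{\sigma\}$ by (M3). If $\lambda>0$ it is {\em reverse Lorenz-like}, that is, Lorenz-like for $-X$. The numbers $\lambda,\mu$ and the matrix $A=DX(\sigma)$ depend on $\sigma$. Decreasing $\eta$, we assume that (M1) and (M2) hold with $2\eta$ in place of $\eta$, and that
\[
\mu-|\lambda|\ge3\eta\quad\text{at every singularity of }\Lambda.
\]
Around each $\sigma$ take smooth coordinates in which $\sigma=0$, the spaces $E^{ss},E^c,E^{uu}$ are orthogonal, $\langle Av,v\rangle\le-\mu|v|^2$ on $E^{ss}$, and $\langle Av,v\rangle\ge\mu|v|^2$ on $E^{uu}$. The definitions do not depend on the metric, so we take it Euclidean in these charts. Put $E^{cs}=E^{ss}\oplus E^c$ and $E^{cu}=E^c\oplus E^{uu}$. Superscripts denote orthogonal components.

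The next lemma will be applied to the difference of two orbits of a vector field $Y$ for which $Y-A$ is $\eps$-Lipschitz.

\begin{lemma}\label{cone}
Let $(E,F,\zeta)$ be $(E^{ss},E^{cu},\lambda)$ or $(E^{cs},E^{uu},\mu)$. Given $0<\kappa<1$ there are $\eps,T>0$ with the following property. If $|v'-Av|\le\eps|v|$ and $|v^E(0)|\le\kappa^{-1}|v^F(0)|$, then the latter inequality persists for $t\ge0$, we have $|v^E(t)|\le\kappa|v^F(t)|$ for $t\ge T$, and $e^{-(\zeta-\eta/4)t}|v^F(t)|$ is nondecreasing.
\end{lemma}

\begin{proof}
The ratio $q=|v^E|/|v^F|$ satisfies $q'\le-3\eta q+\eps(1+q)^2$, which is at most $-\eta q$ on $[\kappa,\kappa^{-1}]$ if $\eps$ is small. Also $|v^F|'\ge(\zeta-\eps(1+q))|v^F|$.
\end{proof}

The following description of the bundles near a singularity goes back to \cite{lgw}.

\begin{lemma}\label{position}
Let $x\in\Lambda\setminus\{\sigma\}$ tend to $\sigma$. If $\sigma$ is Lorenz-like, then $N^s_x\to E^{ss}$ and $N^u_x\oplus\R X(x)\to E^{cu}$. If $\sigma$ is reverse Lorenz-like, then $N^u_x\to E^{uu}$ and $N^s_x\oplus\R X(x)\to E^{cs}$.
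\end{lemma}

\begin{proof}
By symmetry let $\sigma$ be Lorenz-like. Suppose that $x_k\to\sigma$ in $\Lambda\setminus\{\sigma\}$ with $|x_k^{cu}|/|x_k^{ss}|$ bounded. By Lemma \ref{cone} for $-X$, the backward orbits of the $x_k$ grow at rate at least $\mu-\eta/4>|\lambda|$ until they leave a fixed small ball. Their exit points accumulate on a point of $\Lambda\cap W^{ss}(\sigma)\setminus\{\sigma\}$, which is impossible. Hence every limit $\ell$ of the lines $\R X(x)$ lies in $E^{cu}$.

By (M1), a corresponding limit of $N^s_x\oplus N^u_x$ is a dominated splitting of $\ell^\perp$ for the cocycle induced by $e^{tA}$ on the spaces $(e^{tA}\ell)^\perp$, $t\in\R$. The splitting $E^{ss}\oplus(E^{cu}\cap\ell^\perp)$ is also dominated, with rates at most $-\mu$ and at least $\lambda$, and it has the same dimensions. By uniqueness of dominated splittings the two coincide.
\end{proof}

For $v\in N_x$ write $v=v^u+v^\perp$ with $v^u\in N^u_x$ and $v^\perp\perp N^u_x$. Set
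\[
\|v\|=|v^u|,\qquad \cC_\beta(x)=\{v\in N_x:|v^\perp|\le\beta|v^u|\}.
\]
By (M1) the splitting is continuous, the angle between $N^s$ and $N^u$ is bounded below, and there is $K_0$ such that $\psi_t\cC_\beta\subset\cC_{K_0e^{-\eta t}\beta}$ for all $t\ge0$ and all small $\beta$.

We now choose some constants. The constants implied by $O(\cdot)$ depend only on $K_0$ and the matrices $A$. The letter $C$ denotes constants which may also depend on the choices (1)--(3) below, but not on later ones.
\begin{enumerate}
\item Take $\alpha>0$ small compared with the angle between $N^s$ and $N^u$, and such that all quantities $O(\alpha)$ below are less than $1/10$. Take $\kappa$ such that all quantities $O(\kappa)$ are less than $\alpha/2$. Take $\eps\le\kappa$ as in Lemma \ref{cone}.
\item Let $B_\sigma$ be the closed ball of radius $R$ about $\sigma$, and $V=\bigcup_{\sigma\in\Lambda}B_\sigma$. Here $R$ is any number so small that $X-A$ is $\eps/2$-Lipschitz on $2B_\sigma$, and the limits of Lemma \ref{position} hold on $B_\sigma$ up to an angle $\kappa$.
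\item By (M1) and (M2), take $T_0$ such that, on orbit arcs of $\Lambda$ of duration $t\ge T_0$ with ends outside $\Int V$, the map $\psi_t$ sends $\cC_\alpha$ into $\cC_{\alpha/4}$ and multiplies $\|\cdot\|$ on $\cC_\alpha$ by at least $4e^{\eta t}$.
\item Take $T_1>2T_0$ large.
\item Take a small $\delta<R/10$, a small compact neighborhood $U$ of $\Lambda$, and a small $C^1$ neighborhood $\cU$ of $X$.
\end{enumerate}
The choices (4) and (5) are specified in the proof of Lemma \ref{step}. All of them can be made for $X$ and $-X$ at once. We extend $N^s$ and $N^u$ continuously from $\Lambda\setminus\Int V$ to $U\setminus\Int V$. A vector field $Y\in\cU$ is {\em admissible} if it vanishes at the singularities of $\Lambda$ and equals $X$ outside the balls $\frac45B_\sigma$.

A {\em passage} is an orbit arc with ends in $\partial V$ and interior in $\Int V$. A {\em step} is an arc of duration $\tau\ge T_0$, with ends outside $\Int V$, such that either $\tau\le2T_0$ or the arc contains a passage of duration at least $\tau-2T_0$. Every arc of duration at least $T_0$ with ends outside $\Int V$ can be cut into steps. Indeed, let $t_0=0$ and
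\begin{equation}\label{cut}
t_{j+1}=\text{the first time }\ge t_j+T_0\text{ at which the orbit is outside }\Int V,
\end{equation}
and attach to the last step any remainder shorter than $T_0$. A step is {\em long} if $\tau>T_1$. We put $b=|\lambda|+\eta/4$ for a long step whose long passage is at a Lorenz-like singularity, and $b=0$ for all other steps.

For $x\in U\setminus\Int V$ let $\Sigma_x$ be the exponential image of a small ball of $N_x$, which we identify with that ball. Points $y$ near $x$ slide along the flow to a point $\pi_x(y)\in\Sigma_x$. A pair $y,z\in\Sigma_x$ is {\em unstable} if $z-y\in\cC_\alpha(x)$. A {\em $u$-disc} of radius $\rho\le\delta$ at $x$ is the graph in $\Sigma_x$ of an $\alpha$-Lipschitz map, vanishing at $0$, from the closed $\rho$-ball of $N^u_x$ to its orthogonal complement. An {\em $s$-disc} is a $u$-disc for $-X$. Given an arc of $Y$ from $x$ to $x'=Y_\tau(x)$ we write
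\[
d_\tau(y,z)=\max_{0\le t\le\tau}d(Y_t(y),Y_t(z)),\qquad Py=\pi_{x'}(Y_\tau(y)).
\]
The map $P$ is defined when $x'\notin\Int V$ and $d_\tau(x,y)\le\delta$.

\begin{lemma}\label{step}
There is $K_1\ge1$ such that the following holds for every arc in $U$ of an admissible $Y$, of duration $\tau$ and starting at $x\notin\Int V$, and for every unstable pair $y,z\in\Sigma_x$ with $d_\tau(x,y)\le\delta$ and $d_\tau(x,z)\le\delta$.
\begin{enumerate}
\item[(a)] If the arc is a step, then $Pz-Py\in\cC_{\alpha/2}(x')$ and $\|Pz-Py\|\ge2e^{\eta\tau}\|z-y\|$.
\item[(b)] If the arc is a step, then $d_\tau(y,z)\le K_1e^{b\tau}\|Pz-Py\|$.
\item[(c)] If the arc lies in $\Int V$ during $[T_0,\tau]$, then $\|z-y\|\le K_1e^{-\eta\tau}$.
\item[(d)] If $Y=X$ and the arc is a step with $b>0$, whose long passage is at $\sigma$, then every $u$-disc at $x$ of radius at least $K_1e^{-(\mu-\eta/4)\tau}$ meets $W^s(\sigma)$.
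\end{enumerate}
\end{lemma}

\begin{proof}
Consider first arcs of duration at most $T_1$ with ends outside $\Int V$. As $U$ and $\cU$ shrink, they approach arcs of $X$ in $\Lambda$. As $\delta$ shrinks too, $P$ becomes $C^1$ close to the corresponding map $\psi_\tau$. So $Pz-Py$ differs from $\psi_\tau(z-y)$ by an arbitrarily small multiple of $|z-y|$. This gives (a) for $\tau\le T_1$, and in that range (b) and (c) hold if $K_1$ is large. It also shows that an arc of duration at most $2T_0$ sends differences in $\cC_\beta$, $\kappa\le\beta\le\alpha$, to differences in $\cC_{2K_0\beta}$, and changes their lengths by a factor between $C^{-1}$ and $C$.

A long step consists of such an arc from $x$ to a point $p$, a passage from $p$ to $q$ in some $B_\sigma$, and another such arc from $q$ to $x'$. Let the orbits of $y,z$ cross $\Sigma_p$ at $y_0,z_0$ and $\Sigma_q$ at
\[
y_1=Y_{l}(y_0),\qquad z_1=Y_{l+\theta}(z_0).
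\]
Here $|l-\tau|\le2T_0+1$ and $|\theta|\le C\delta$, and between these crossings the orbits stay in $2B_\sigma$. Put $w=z_0-y_0\in\cC_{2K_0\alpha}(p)$ and $w'=z_1-y_1$.

We claim that $w$ makes an angle $O(\alpha)$ with $E^{uu}$. If $\sigma$ is reverse Lorenz-like this follows from Lemma \ref{position}. Let $\sigma$ be Lorenz-like. If $T_1$ is large then $|p^{uu}|\le\kappa|p^{cs}|$, for otherwise Lemma \ref{cone} would bound the duration of the passage. So $X(p)$ makes an angle $O(\kappa)$ with $E^{cs}$. By Lemma \ref{position}, $X(p)$ then makes an angle $O(\kappa)$ with $E^c$, and $N^u_p$ an angle $O(\kappa)$ with $E^{uu}$. The claim follows.

Apply Lemma \ref{cone} with $F=E^{uu}$ to $v(t)=Y_t(z_0)-Y_t(y_0)$. For $T_1$ large, $v(l)$ makes an angle at most $\kappa$ with $E^{uu}$, and
\begin{equation}\label{uu}
|v(l)|\ge C^{-1}e^{(\mu-\eta/4)\tau}|w|,\qquad \max_{0\le t\le l}|v(t)|\le C|v(l)|.
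\end{equation}
The first inequality does not use that the arc leaves $B_\sigma$ at its end. Since $|v|\le4R$, it also proves (c). Moreover $w'=v(l)+\theta\xi$, where $\xi$ is an average of $X$ near $q$, so that $|\xi-X(q)|\le\kappa|X(q)|$ if $\delta$ is small.

Suppose that $\sigma$ is reverse Lorenz-like. Then $X(q)$ makes an angle $O(\kappa)$ with $E^{cs}$, so it is almost orthogonal to $v(l)$. As $w'\perp X(q)$, we get $|\theta\xi|=O(\kappa)|v(l)|$. Hence $w'\in\cC_{O(\kappa)}(q)$ and $|v(l)|\le2|w'|$.

Suppose that $\sigma$ is Lorenz-like, and put $\tilde v(t)=Y_{t+\theta}(z_0)-Y_t(y_0)$. Then $\tilde v(0)=w+\theta\xi_0$ with $\xi_0$ close to $X(p)$. The two summands are close in direction to the orthogonal spaces $E^{uu}$ and $E^c$. Therefore
\[
|\tilde v^{ss}(0)|\le|\tilde v^{cu}(0)|\quad\text{and}\quad|\tilde v(0)|\ge C^{-1}|\theta|.
\]
By Lemma \ref{cone} with $F=E^{cu}$, the vector $w'=\tilde v(l)$ makes an angle at most $\kappa$ with $E^{cu}$, and $|\theta|\le Ce^{b\tau}|w'|$. Since $w'\perp X(q)$, Lemma \ref{position} gives $w'\in\cC_{O(\kappa)}(q)$. Also $|v(l)|\le|w'|+C|\theta|\le Ce^{b\tau}|w'|$.

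In both cases, then, $w'\in\cC_{O(\kappa)}(q)$ and $|v(l)|\le Ce^{b\tau}|w'|$. With (\ref{uu}) and $\mu-\eta/4-b\ge2\eta$, this gives $|w'|\ge C^{-1}e^{2\eta\tau}|w|$. After the last arc the difference lies in $\cC_{O(\kappa)}\subset\cC_{\alpha/2}$, and (a) follows for $T_1$ large. The times at which the orbits of $y$ and $z$ reach $\Sigma_p$ differ by at most $C|z-y|$. So $d_\tau(y,z)\le C(\max|v|+|z-y|)$, and (b) follows from (\ref{uu}) and (a).

For (d), the local stable manifold of $\sigma$ is a $\kappa$-Lipschitz graph over $E^{cs}$. Let $\bar p$ be its point with $\bar p^{cs}=p^{cs}$. Lemma \ref{cone}, applied to the orbits of $p$ and $\bar p$, gives $|p-\bar p|\le Ce^{-(\mu-\eta/4)\tau}$. The image in $\Sigma_p$ of a $u$-disc of radius $\rho$ contains an $O(\alpha)$-Lipschitz graph through $p$ over a ball of $E^{uu}$ of radius $\rho/C$. The two graphs intersect when $\rho/C\ge2|p-\bar p|$.
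\end{proof}

Put $\rho_0=\delta/K_1$, and let $\bar b$ be the largest possible value of $b$.

\begin{lemma}\label{disc}
For a step of $X$ in $\Lambda$ from $x$ to $x'$, and a $u$-disc $D$ of radius $\rho$ at $x$, the set $P(\{y\in D:d_\tau(x,y)\le\delta\})$ contains a $u$-disc at $x'$ of radius $\min\{2e^{\eta\tau}\rho,\ \rho_0e^{-b\tau}\}$.
\end{lemma}

\begin{proof}
Let $G=\{y\in D\setminus\partial D:d_\tau(x,y)<\delta\}$ and $g(y)=(Py)^u$. By Lemma \ref{step}(a), $g$ is injective on $\overline G$. By invariance of domain, $g(G)$ is an open neighborhood of $0$ in $N^u_{x'}$. A point $y\in\overline G\setminus G$ lies in $\partial D$ or satisfies $d_\tau(x,y)=\delta$. In the first case $|g(y)|\ge2e^{\eta\tau}\rho$ by (a), and in the second $|g(y)|\ge\rho_0e^{-b\tau}$ by (b). So $g(\overline G)$ contains the ball of the stated radius. Over this ball, $P(\overline G)$ is an $\alpha$-Lipschitz graph by (a).
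\end{proof}

This yields the version of Pesin's stable manifold theorem that we need.

\begin{lemma}\label{typical}
Suppose that the backward orbit of $x\in\Lambda\setminus V$ is equidistributed with respect to an invariant measure $\nu$ with $\nu(M\setminus V)>0$. Then there is a $u$-disc at $x$ such that the backward orbit of each of its points accumulates on the closure of the orbit of $x$.
\end{lemma}

\begin{proof}
The backward time averages of $d(\cdot,V)$ along the orbit of $x$ have a positive limit, and this function vanishes on passages. So a passage ending at time $-t$ has duration $o(t)$. Cut the backward orbit into steps from $x_{j+1}$ to $x_j=X_{-t_j}(x)$, with $t_0=0$. Their durations satisfy $\tau_j=o(t_j)$.

Take a $u$-disc of radius $\rho_0$ at $x_k$ and apply Lemma \ref{disc} $k$ times. We obtain a $u$-disc $D_k$ at $x$ of radius
\[
\rho=\rho_0\inf_{j\ge0}e^{\eta t_j-\bar b\tau_j}>0.
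\]
By Lemma \ref{step}(a), for $j\le k$ the backward orbit of each point of $D_k$ crosses $\Sigma_{x_j}$ at a point $y_j$ with $\|y_j-x_j\|\le\delta e^{-\eta t_j}$. A uniform limit of a subsequence of the $D_k$ has this property for all $j$.
\end{proof}

For $X\in\cM^1$ let $L(X)$ be the set of points all of whose neighborhoods meet infinitely many nonsingular classes. It is compact and invariant. It lies in the union of the singular classes, because the other classes are isolated. As there are finitely many singularities, $X$ has finitely many classes if and only if $L(X)=\emptyset$.

\begin{lemma}\label{limit}
If $X\in\cM^1$, then every ergodic measure on $L(X)$ is the Dirac measure of a singularity, and every singularity of $L(X)$ is active in $L(X)$. In particular, $L(X)$ has zero entropy, and it contains a singularity unless it is empty.
\end{lemma}

\begin{proof}
If $\sigma\in L(X)$, then periodic orbits of distinct classes pass arbitrarily close to $\sigma$. Their entry and exit points for a small ball about $\sigma$ accumulate on regular points of $W^s(\sigma)$ and $W^u(\sigma)$. These points lie in $L(X)$, so $\sigma$ is active.

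Suppose that $\nu$ is an ergodic measure on $L(X)$ with $\nu(\Sing(X))=0$. Choose a regular point $z$ in its support whose forward and backward orbits are both equidistributed with respect to $\nu$. Let $H$ be the class of $z$. There are periodic orbits $\gamma_k$ in distinct nonsingular classes and points $z_k\in\gamma_k$ with $z_k\to z$. The $\gamma_k$ accumulate only on $H$, and they are not contained in $H$. Passing to a subsequence and reversing time if necessary, we may assume that no orbit of $W^u(\gamma_k)$ accumulates on $H$ in the future, since otherwise there would be chains from $\gamma_k$ to $H$ and back.

By Lemma \ref{known}(1), after discarding finitely many $k$ the compact set $\Lambda=H\cup\bigcup_k\gamma_k$ is multi-singular hyperbolic, with active singularities. Apply the previous constructions to it, with $R$ so small that $z\notin V$. For large $k$, cut into steps an arc which goes from $z_k$ to $z_k$ around $\gamma_k$ sufficiently many times, and repeat these steps periodically. The manifold $W^u(\gamma_k)$ contains a $u$-disc at $z_k$. By Lemma \ref{disc} it contains $u$-discs at the successive ends of the steps, with radii $r_j$ satisfying
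\[
r_{j+1}=\min\{2e^{\eta\tau_j}r_j,\ \rho_0e^{-b_j\tau_j}\}.
\]
None of these discs meets the stable manifold of a singularity of $H$. So if $b_j>0$, then Lemma \ref{step}(d) gives $r_j<K_1e^{-(\mu-\eta/4)\tau_j}$, and hence
\[
\rho_0e^{-b_j\tau_j}\ge\rho_0K_1^{-1}e^{2\eta\tau_j}r_j.
\]
This is at least $2r_j$ when $\tau_j\ge T_2$, where $T_2$ does not depend on $k$. In all cases, therefore, $r_{j+1}\ge\min\{2r_j,\rho_*\}$ with $\rho_*=\rho_0e^{-\bar bT_2}$. It follows that $W^u(\gamma_k)$ contains a $u$-disc of radius $\rho_*$ at $z_k$.

By Lemma \ref{typical} for $-X$, there is an $s$-disc at $z$ whose forward orbits accumulate on $H$. Since $z_k\to z$ and $\alpha$ is small compared with the angle between $N^s$ and $N^u$, the image under $\pi_z$ of the above $u$-disc meets this $s$-disc for large $k$. This is a contradiction. The last assertion follows from the variational principle and the existence of ergodic measures.
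\end{proof}

The next lemma is the only perturbation in the proof.

\begin{lemma}\label{escape}
Let $X\in\cX^r$, and let $\Lambda$ be a multi-singular hyperbolic set with active singularities and zero topological entropy. Let $\sigma\in\Lambda$ be Lorenz-like. Then there are a compact neighborhood $U$ of $\Lambda$ and vector fields $Y$, arbitrarily $C^r$ close to $X$ and equal to $X$ near $\sigma$, such that no regular orbit of $Y$ in $W^u(\sigma)$ is contained in $U$.
\end{lemma}

\begin{proof}
Fix constants as above, and take $\delta_1$ much smaller than $\delta$. Since the entropy is zero, for some $T>0$ the set $\Lambda$ has a $(T,\delta_1/3)$-spanning subset with at most $e^{\eta T/2}$ points. Shrink $U$ and $\cU$ so that each arc of duration $T$ in $U$, of any admissible field, stays within $\delta_1/2$ of the $X$-orbit of one of these points. Then, for every $k$, the arcs of duration $kT$ in $U$ of all admissible fields fall into at most $e^{\eta kT/2}$ {\em types}, and two arcs of the same type are $\delta_1$-close at all times.

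{\em The family.} Let $Q=W^u_{loc}(\sigma)\cap\{R/2\le|x|\le3R/4\}$, and let $e$ be a unit vector of $E^c$. Take a $C^\infty$ function $0\le\chi\le1$ which equals $1$ near $Q$ and is supported in a thin neighborhood of $Q$. Put
\[
X^a=X+a\chi e,\qquad|a|\le a_0.
\]
Let $T_3\ge T_0$ be a large number, to be fixed below. If the support of $\chi$ is thin enough, and then $a_0$ is small enough, the fields $X^a$ are admissible and have the following property:
\begin{itemize}
\item[($*$)] An orbit of $X^a$ which meets the support of $\chi$ at time $t$ lies in $\frac9{10}B_\sigma$ during $[t-T_3,t]$, and reaches the boundary of $\frac32B_\sigma$ during $[t,t+T_4]$.
\end{itemize}
The first part holds because the backward $X$-orbit of $Q$ stays in $\frac34B_\sigma$. The second follows from Lemma \ref{cone}, with $T_4$ depending only on $A$. The constants $C$ and $O(\cdot)$ below do not depend on $T_3$ or $\chi$.

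Call $a$ {\em bad} if some regular orbit of $X^a$ in $W^u(\sigma)$ is contained in $U$. For each bad $a$ choose one such orbit, and parametrize it so that it first reaches $\partial B_\sigma$ at time $0$. Let $x(t)$ and $y(t)$ be the orbits chosen for $a$ and $a'$, and put $\Delta=|a-a'|$. We claim that, if their arcs over $[0,kT]$ have the same type, then
\begin{equation}\label{sep}
\Delta\le C'e^{-\eta kT},
\end{equation}
with $C'$ independent of $k,a,a'$.

Let $0=t_0<\dots<t_m\le kT$ be all the times up to $kT$ given by (\ref{cut}) for the orbit $x(t)$. Put $x_j=x(t_j)$ and $y_j=\pi_{x_j}(y(t_j))$. We show by induction that, for some $c\ge C^{-1}$,
\begin{equation}\label{ind}
y_j-x_j\in\cC_\alpha(x_j)\quad\text{and}\quad\|y_j-x_j\|\ge c\Delta e^{\eta t_j}.
\end{equation}

{\em The case $j=0$.} For this computation shift time slightly along $y$ so that $y(0)=y_0$. For $t\le0$ the difference $v=y-x$ is bounded and satisfies
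\[
v'=Av+g+(a'-a)\chi(y)e,\qquad|g|\le\eps|v|.
\]
Let $S=\sup_{t\le0}|v(t)|$. Recall that $\lambda<0$. We use variation of constants, from $-\infty$ for the component $v^{cs}$ and from $0$ for $v^{uu}$. This gives
\[
S=O(|v(0)|+\Delta+\eps S),\qquad|v^{ss}(0)|=O(\eps S),
\]
\[
v^c(0)=(a'-a)\Big(\int_{-\infty}^0e^{-\lambda s}\chi(y(s))\,ds\Big)e+O(\eps S).
\]
For $a_0$ small, $y$ crosses the shell $\{R/2\le|x|\le3R/4\}$ inside $\{\chi=1\}$. The crossing happens during $[-T_4,0]$ and lasts a time bounded below in terms of $A$. So the integral is bounded below in terms of $A$, and $\Delta=O(|v(0)|+\eps S)$. As $\eps$ is small, we conclude that
\[
S=O(|v(0)|),\qquad\Delta=O(|v(0)|),\qquad|v^{ss}(0)|=O(\eps)|v(0)|.
\]
Since $v(0)\perp X(x_0)$, Lemma \ref{position} gives $v(0)\in\cC_{O(\kappa)}(x_0)$. This proves (\ref{ind}) for $j=0$.

{\em The inductive step.} Let $j<m$ and $\tau_j=t_{j+1}-t_j$. Let both orbits of $y_j$, under $X^{a'}$ and under $X^a$, start at time $t_j$. The first is a small time shift of $y$, so it stays within $C\delta_1\le\delta/2$ of $x$ until time $kT$. The second coincides with it until it meets the support of $\chi$. If this happens at a time $t\le t_{j+1}$, then ($*$) and (\ref{cut}) give
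\begin{equation}\label{kick}
t\ge t_j+T_3\quad\text{and}\quad t_{j+1}\le t+T_4.
\end{equation}
By Gronwall's inequality the two orbits then stay within $C\Delta$ of each other during the step.

For $a_0$ small, Lemma \ref{step}(a) thus applies to $X^a$ and the pair $x_j,y_j$. The image $\tilde y$ of $y_j$ satisfies
\[
\tilde y-x_{j+1}\in\cC_{\alpha/2}(x_{j+1}),\qquad\|\tilde y-x_{j+1}\|\ge2e^{\eta\tau_j}\|y_j-x_j\|.
\]
Either $y_{j+1}=\tilde y$, or else $\tau_j\ge T_3$ and
\[
|y_{j+1}-\tilde y|\le C\Delta\le Cc^{-1}e^{-\eta T_3}\|\tilde y-x_{j+1}\|.
\]
Fix $T_3$ so that $Cc^{-1}e^{-\eta T_3}\le\alpha/10$. Then (\ref{ind}) holds for $j+1$ in both cases.

{\em Conclusion.} The $X^{a'}$-orbit of $y_m$ does not meet the support of $\chi$ during $[t_m,kT-T_4]$. Otherwise the argument for (\ref{kick}) would produce a time $t_{m+1}\le kT$. So on this interval it is an orbit of $X^a$, and Lemma \ref{step}(c) gives
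\[
\|y_m-x_m\|\le K_1e^{-\eta(kT-T_4-t_m)}.
\]
This is trivially true if the interval is empty. Together with (\ref{ind}) it proves (\ref{sep}).

Hence, for every $k$, the bad parameters are covered by $e^{\eta kT/2}$ sets of diameter at most $C'e^{-\eta kT}$. They form a set of Lebesgue measure zero. Since $X^a\to X$ in $\cX^r$ as $a\to0$, we can take $Y=X^a$ with $a$ small and not bad.
\end{proof}

The conclusion of this lemma persists when $U$ shrinks. It also persists under $C^1$ small perturbations of $Y$, because $U$ and a fundamental domain of $W^u(\sigma)$ are compact. For a reverse Lorenz-like singularity, the lemma applied to $-X$ gives the same conclusion for $W^s(\sigma)$. We are ready to prove the main result.

\begin{proof}[Proof of Theorem A]
The set $\cM^r$ is open in $\cX^r$, so it is a Baire space. The statement is local. We therefore work in an open subset of $\cM^r$ on which the singularities are the continuations of finitely many given ones, and we denote each continuation by the same letter.

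Let $\{O_i\}$ be a countable basis of open sets of $M$. Let $n_i(Y)\in\{0,1,\dots,\infty\}$ be the number of nonsingular classes of $Y$ which meet $O_i$. Such classes persist, so $n_i$ is lower semicontinuous. Hence there is a residual set $\mathcal R$ of vector fields at which all the $n_i$ are continuous. If $X\in\mathcal R$ and $W$ is an open neighborhood of $L(X)$, then
\begin{equation}\label{usc}
L(Y)\subset W\quad\text{for all $Y$ close to $X$ in $\cX^r$}.
\end{equation}
Indeed, $M\setminus W$ is covered by finitely many $O_i$ with $n_i(X)<\infty$, and these $n_i$ are constant near $X$.

For a singularity $\sigma$, let $\mathcal G_\sigma$ be the interior of $\{Y:\sigma\notin L(Y)\}$. We show that every $X\in\mathcal R$ lies in the closure of $\mathcal G_\sigma$. If $\sigma\notin L(X)$, this follows from (\ref{usc}). Otherwise let $\Lambda=L(X)\cap C(\sigma)$. By Lemma \ref{limit} it has active singularities and zero entropy. Reversing time if necessary, assume that $\sigma$ is Lorenz-like, and take $U$ from Lemma \ref{escape}.

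The set $L(X)\setminus\Lambda$ is compact, since there are finitely many singular classes. Shrinking $U$, we find a compact neighborhood $U'$ of $L(X)\setminus\Lambda$ disjoint from $U$. By (\ref{usc}), $L(Y)\subset U\cup U'$ for all $Y$ near $X$. Arbitrarily close to $X$ there is an open set of fields $Y$ for which no regular orbit in $W^u(\sigma)$ is contained in $U$. If one of them had $\sigma\in L(Y)$, then by Lemma \ref{limit} the set $L(Y)$ would contain a regular orbit in $W^u(\sigma)$. By connectedness this orbit would lie in $U$, which is impossible. So these fields belong to $\mathcal G_\sigma$.

Thus $\mathcal G=\bigcap_\sigma\mathcal G_\sigma$ is open and dense. For $Y\in\mathcal G$ the set $L(Y)$ contains no singularity, so it is empty by Lemma \ref{limit}. Hence $Y$ has finitely many classes.

The number of nonsingular classes is finite and lower semicontinuous on $\mathcal G$, so it is locally constant on an open and dense subset. The sets $\{Y:C(\sigma)=C(\sigma')\}$ and $\{Y:C(\sigma)\ne\{\sigma\}\}$ are closed, so their boundaries are nowhere dense. Removing these boundaries we obtain an open and dense set $\mathcal O^r$, on which the number of classes is locally constant.

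Let $X\in\mathcal O^r$. Its nontrivial nonsingular classes are basic sets, which have positive entropy. Suppose that a nontrivial class $C(\sigma)$ has zero entropy, and apply Lemma \ref{escape} to it, for $X$ or $-X$. For the resulting fields $Y$ close to $X$, the class of $\sigma$ is still nontrivial and is contained in $U$. So $\sigma$ is active in it, contradicting the lemma. Therefore every nontrivial class has positive entropy. By Lemma \ref{known}(4), it is accumulated by periodic orbits, and it contains some of them because there are only finitely many classes. The assertion about star flows follows from Lemma \ref{known}(2).
\end{proof}

\begin{proof}[Proof of the Corollary]
A $C^1$-generic vector field without points accumulated by hyperbolic periodic orbits of different Morse indices is a star flow \cite{am}. So in both cases we may assume that $X\in\mathcal O^1$. Generically, a class containing a periodic orbit is its homoclinic class \cite{bc}, and thus it is transitive with dense periodic orbits. By Theorem A there are finitely many classes, and each is a singularity or contains a periodic orbit. This gives the decomposition.

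Each class is isolated. Indeed, an orbit contained in a small neighborhood of it has both limit sets in it, and hence belongs to it. So the Lyapunov stable classes are attractors. They are sinks or sectional-hyperbolic by \cite[Theorem C]{sgw}. By \cite{mp2}, $\omega(x)$ is Lyapunov stable for a residual set of points $x$. A transitive set containing a nonempty compact Lyapunov stable invariant set equals it, so these $\omega(x)$ are classes. Hence the union of the basins of the attractors, which is open, is dense. Finally, for $n\le4$ every class is hyperbolic, or sectional-hyperbolic for $X$ or $-X$, by \cite{mp} and \cite[Theorem D]{sgw}.
\end{proof}

To prove Theorem B we realize the period-doubling cascade by an interval map which is expanding outside a plateau. Maps with plateaus were used to realize prescribed combinatorics in \cite{mt}. In the flow, the plateau will become a hole bounded by the stable manifolds of two singularities. For $a\in[1,2]$ put
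\[
f(x)=a\ \text{ if }|x|\le1,\qquad f(x)=a-8\sqrt{|x|-1}\ \text{ if }|x|\ge1.
\]

\begin{lemma}\label{interval}
For some $a\in[1,5/4]$ the map $f$ sends $[-a,a]$ into itself and has periodic points $p_0,p_1,\ldots\in[-a,a]$ whose orbits avoid $[-1,1]$, with the following property: if $m>k$, there are no arbitrarily fine pseudo-orbits from $p_m$ to $p_k$.
\end{lemma}

\begin{proof}
Let $q(x)=1-sx^2$ be the Feigenbaum quadratic map, and put $e_j=q^j(0)$. We use the following classical facts (c.f. \cite{ms}). The $e_j$, $j\ge1$, are nonzero, and their signs $\epsilon_j$ are not eventually periodic. For every $k\ge0$ the interval $[-|e_{2^k}|,|e_{2^k}|]$ and its first $2^k-1$ images are pairwise disjoint, and $q^{2^k}$ maps it into itself. After conjugating by $x\mapsto-x$ if necessary, the iterates $u_j$ of $0$ under this return map satisfy
\begin{equation}\label{order}
u_2<0<u_4<-u_2<u_3<u_1.
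\end{equation}

The maps $g_\pm(y)=\pm\big(1+\max\{a-y,0\}^2/64\big)$ are $\frac18$-Lipschitz on $[-2,2]$, take values in $\pm[1,5/4]$, and satisfy $f(g_\pm(y))=\min\{y,a\}$. So the limits
\[
c_j=\lim_{i\to\infty}g_{\epsilon_j}\circ\dots\circ g_{\epsilon_{j+i}}(0),\qquad j\ge1,
\]
exist and depend continuously on $a$. As $c_1\in[1,5/4]$, we can choose $a$ with $c_1=a$.

The maps $g_\pm$ are weakly monotone, in the same directions as the inverse branches of $q$. Pulling back from the first place where two sign sequences differ, we see that $e_i<e_j$ implies $c_i\le c_j$. In particular $c_j\le a$, so $f(c_j)=c_{j+1}$. The $c_j$ are distinct, because their signs are not eventually periodic. Hence $c_{j+1}<a$, that is, $|c_j|>1$. Since $f$ and $q$ are even, the points $\pm c_j$ are ordered as the points $\pm e_j$, with $[-1,1]$ in the place of $0$.

The facts recalled above depend only on this order. So they hold for $f$ and the intervals $I_k=[-|c_{2^k}|,|c_{2^k}|]$, where $I_0=[-a,a]$. Let $G$ be the map $f^{2^k}$ on $I_k$, normalized as in (\ref{order}). It is even, constant on $[-1,1]$, and decreasing with $G'<-1$ to the right of $1$. Since $G(-u_2)=u_3>-u_2$ and $G(u_3)=u_4<u_3$, it has a repelling fixed point $p_k\in(-u_2,u_3)$. The $f$-orbit of $p_k$ meets $I_k$ only at $p_k$, so it avoids $[-1,1]$.

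Take $p'$ slightly smaller than $p_k$ and put $J=[-p',p']$. Then
\[
G^2(J)=[u_2,G^2(p')]\subset\Int J.
\]
So a sufficiently fine pseudo-orbit of $f$ starting in $J$ returns to $J$ every $2^{k+1}$ iterates. It cannot reach $p_k$, since it could then be continued along the orbit of $p_k$, which misses $J$. Finally, $p_m\in I_{k+1}\subset J$ for $m>k$.
\end{proof}

\begin{proof}[Proof of Theorem B]
We first build a local model, as for the geometric Lorenz attractor. Take $a$ from Lemma \ref{interval}. Let $D=\{y\in\R^{n-2}:|y|\le2\}$, let $y_*\in D$ be a unit vector, and put $\Sigma=[-2,2]\times D$. Take two copies $B_\pm$ of $[-1,1]\times D\times[-1,1]$, with coordinates $(\xi,y,z)$ and the linear vector field $(2\xi,-4y,-z)$. Call their singularities $\sigma_\pm$.

Take a flow box $\Sigma\times[0,1]$, and identify $\Sigma$ with its entrance face. Glue the part $|x\mp1|\le1/2$ of its exit face to $B_\pm$ by
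\[
(x,y)\mapsto(\xi,y,z)=(|x|-1,y,1).
\]
To the part $\{\xi=1,\ |y|\le1,\ -1/16\le z\le3/8\}$ of $\partial B_\pm$ attach a flow box of length one, and glue its exit face into $\Sigma$ by
\[
(y,z)\mapsto(a-8z,\ \pm y_*+y/2).
\]
The two images are disjoint. Using flow-box charts across the glued faces, the interior of the resulting compact space becomes a smooth manifold with a smooth vector field $X^0$.

An orbit starting at $(x,y)\in\Sigma$ with $|x|<1$ leaves the space, and one with $x=\pm1$ converges to $\sigma_\pm$. If $\xi=|x|-1\in(0,9/64]$, the orbit spends a time $t=-\frac12\log\xi$ in $B_\pm$, where $\pm$ is the sign of $x$. It returns to $\Sigma$ after time $t+2$, at the point
\[
\big(f(x),\ \pm y_*+\xi^2y/2\big).
\]
The branch $\xi>0$ of $W^u(\sigma_\pm)$ reaches $\Sigma$ at $x=a=f(\pm1)$, and the other branch leaves the space. Let $\Lambda$ be the maximal invariant set. On $\Lambda\cap\Sigma$ we have $0\le|x|-1\le1/8$ and $|y|\le3/2$. It follows that $\Lambda$ lies in the interior, so it is a compact isolated invariant set.

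We check that $\Lambda$ is sectional-hyperbolic. The $y$-directions form an invariant bundle $E$, and a return multiplies its vectors by $\xi^2/2=e^{-4t}/2$. On the quotient by $E$, in the basis $(\partial_x,X^0)$, a return acts by a triangular matrix. Its diagonal entries have moduli $4\xi^{-1/2}$ and $1$, and its off-diagonal entry has modulus $1/(2\xi)$. So its determinant has modulus $4e^t$, and its inverse has norm at most $\xi^{-1/2}=e^t$. Along incomplete passages through $B_\pm$, the rates are $-4$ on $E$, and $2$ and $-1$ on the quotient. Hence $E$ is uniformly contracted and dominated with respect to the quotient, on which area is uniformly expanded. Domination provides an invariant complement to $E$, and the assertion follows.

Next we complete the flow. Let $M$ be the double of a compact connected neighborhood of $\Lambda$ with smooth boundary. By the theorem of Wilson and Yorke \cite{wy}, an isolated invariant set has a smooth monotone Lyapunov function. That is, on a compact neighborhood $N_0$ of $\Lambda$ there is a $C^\infty$ function $h$ with $h=0$ on $\Lambda$ and $dh(X^0)<0$ on $N_0\setminus\Lambda$. Extend $h$ to $M$ so that its critical points outside $\Lambda$ form a finite set $Z$ of nondegenerate ones. Put
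\[
X=\varphi X^0-(1-\varphi)\nabla h,
\]
where $0\le\varphi\le1$ is smooth, equal to $1$ near $\Lambda$, and supported in $\Int N_0$. Then $dh(X)<0$ outside $\Lambda\cup Z$, and $h$ takes finitely many values on $\Lambda\cup Z$. So the chain recurrent set of $X$ lies in $\Lambda\cup Z$ (c.f. \cite{co}). The points of $Z$ are hyperbolic singularities. By Lemma \ref{known}(3), applied to each nontrivial class, $X$ is multi-singular hyperbolic, and hence a star flow.

Since the return map contracts the $y$-direction, each point $p_k$ of Lemma \ref{interval} lifts to a periodic orbit $\gamma_k\subset\Lambda$. Suppose that $\gamma_k$ and $\gamma_m$, with $m>k$, are in the same class. Then there are arbitrarily fine chains from $\gamma_m$ to $\gamma_k$ inside $\Lambda$. The $x$-coordinates of their successive crossings of $\Sigma$ form arbitrarily fine pseudo-orbits of $f$. Away from the singularities this holds by continuity. A piece of chain which comes close to $\sigma_\pm$ has crossed $\Sigma$ near $x=\pm1$. Being in $\Lambda$, it leaves along the branch $\xi>0$ of $W^u(\sigma_\pm)$, and so it next crosses $\Sigma$ near $x=f(\pm1)$. This contradicts Lemma \ref{interval}. Therefore the orbits $\gamma_k$ lie in pairwise distinct classes.
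\end{proof}

\begin{thebibliography}{99}

\bibitem{ao} N. Aoki, The set of Axiom A diffeomorphisms with no cycles, {\em Bol. Soc. Brasil. Mat.} 23 (1992).

\bibitem{am} A. Arbieto, C. A. Morales, A dichotomy for higher-dimensional flows, {\em Proc. Amer. Math. Soc.} 141 (2013).

\bibitem{ams} A. Arbieto, C. A. Morales, B. Santiago, Lyapunov stability and sectional-hyperbolicity for higher-dimensional flows, {\em Math. Ann.} 361 (2015); arXiv:1201.1464.

\bibitem{bm} S. Bautista, C. A. Morales, On the intersection of sectional-hyperbolic sets, {\em J. Mod. Dyn.} 9 (2015).

\bibitem{bc} C. Bonatti, S. Crovisier, R\'ecurrence et g\'en\'ericit\'e, {\em Invent. Math.} 158 (2004).

\bibitem{bdl} C. Bonatti, A. da Luz, Star flows and multisingular hyperbolicity, {\em J. Eur. Math. Soc.} 23 (2021).

\bibitem{co} C. Conley, {\em Isolated invariant sets and the Morse index}, CBMS Regional Conference Series 38, Amer. Math. Soc., 1978.

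\bibitem{clyz} S. Crovisier, A. da Luz, D. Yang, J. Zhang, On the notions of singular domination and (multi-)singular hyperbolicity, {\em Sci. China Math.} 63 (2020); arXiv:2003.07099.

\bibitem{cy} S. Crovisier, D. Yang, Robust transitivity of singular hyperbolic attractors, {\em Math. Z.} 298 (2021).

\bibitem{dl} A. da Luz, Star flows with singularities of different indices, arXiv:1806.09011.

\bibitem{gw} S. Gan, L. Wen, Nonsingular star flows satisfy Axiom A and the no-cycle condition, {\em Invent. Math.} 164 (2006).

\bibitem{GW} J. Guckenheimer, R. F. Williams, Structural stability of Lorenz attractors, {\em Publ. Math. IH\'ES} 50 (1979).

\bibitem{h} S. Hayashi, Diffeomorphisms in $\mathcal F^1(M)$ satisfy Axiom A, {\em Ergodic Theory Dynam. Systems} 12 (1992).

\bibitem{lgw} M. Li, S. Gan, L. Wen, Robustly transitive singular sets via approach of an extended linear Poincar\'e flow, {\em Discrete Contin. Dyn. Syst.} 13 (2005).

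\bibitem{lsww} M. Li, Y. Shi, S. Wang, X. Wang, Measures of intermediate entropies for star vector fields, {\em Israel J. Math.} 240 (2020); arXiv:1808.08700.

\bibitem{ms} W. de Melo, S. van Strien, {\em One-dimensional dynamics}, Springer, 1993.

\bibitem{mt} J. Milnor, C. Tresser, On entropy and monotonicity for real cubic maps, {\em Comm. Math. Phys.} 209 (2000).

\bibitem{mp} C. A. Morales, M. J. Pacifico, A dichotomy for three-dimensional vector fields, {\em Ergodic Theory Dynam. Systems} 23 (2003).

\bibitem{mp2} C. A. Morales, M. J. Pacifico, Lyapunov stability of $\omega$-limit sets, {\em Discrete Contin. Dyn. Syst.} 8 (2002).

\bibitem{pyy0} M. J. Pacifico, F. Yang, J. Yang, Entropy theory for sectional hyperbolic flows, {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 38 (2021).

\bibitem{pyy} M. J. Pacifico, F. Yang, J. Yang, An entropy dichotomy for singular star flows, {\em Trans. Amer. Math. Soc.} 376 (2023); arXiv:2101.09480.

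\bibitem{pt} J. Palis, F. Takens, Cycles and measure of bifurcation sets for two-dimensional diffeomorphisms, {\em Invent. Math.} 82 (1985).

\bibitem{rv} E. Rego, K. J. Vivas, A trichotomy for generic sectional-hyperbolic chain-recurrent classes, arXiv:2601.01318.

\bibitem{sgw} Y. Shi, S. Gan, L. Wen, On the singular-hyperbolicity of star flows, {\em J. Mod. Dyn.} 8 (2014); arXiv:1310.8118.

\bibitem{wy} F. W. Wilson, J. A. Yorke, Lyapunov functions and isolating blocks, {\em J. Differential Equations} 13 (1973).

\bibitem{zgw} S. Zhu, S. Gan, L. Wen, Indices of singularities of robustly transitive sets, {\em Discrete Contin. Dyn. Syst.} 21 (2008).

\end{thebibliography}

\end{document}
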